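\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}

\title[The derived generalized Chern character]{The derived generalized Chern character and chromatic splitting in coheight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Torii recovered the $n$-th Morava $K$-theory of a finite spectrum, with its operations, as the $S_{n+1}$-invariants of a theory of height $n+1$. In this note we determine the higher cohomology groups. For odd $p$ we deduce that $K(n)_*(L_{K(n+1)}S^0)$ has dimension $2\sum_i\binom{n}{i(p-1)}$. At every prime, strong chromatic splitting in coheight one holds if and only if $p>n+1$. The weak form fails whenever $p$ is odd and $p-1$ divides $n$, and it holds when $p=2$ and $n$ is odd.
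\end{abstract}

\maketitle

\section{Introduction}

Chromatic homotopy theory examines a finite spectrum one height at a time, and it then has to explain how adjacent heights fit together. The classical Chern character compares the heights $1$ and $0$. Ando, Morava and Sadofsky \cite{AMS} found an analogue for the heights $n+1$ and $n$, and Torii \cite{T1,T2} made it equivariant for the Morava stabilizer groups $S_{n+1}$ and $S_n$.

We recall Torii's result. Let $E=E_{n+1}/I_n$, with $E_*=k[[u_n]][u^{\pm1}]$, and let $K$ be the even-periodic $n$-th Morava $K$-theory, with $K_*=k[w^{\pm1}]$. Their formal groups become isomorphic over a Galois extension $L$ of $k((u_n))$, on which $S_n\times S_{n+1}$ acts. Put $L_*=L[u^{\pm1}]$ and
\[ \mathcal F^s(-)=H^s(S_{n+1};L_*\otimes_{E_*}-). \]
The main theorem of \cite{T2} states that for $p$ odd and $Z$ finite, the generalized Chern character $\Theta$ induces an isomorphism of $K_*(K)$-comodules $\mathcal F^0(E^*(Z))\cong K^*(Z)$. A version for Morava $E$-theory, again in degree $0$, is given in \cite{T3}.

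The motivation was Hopkins' chromatic splitting conjecture \cite{Ho}. In coheight one it concerns the unit
\[ \eta\colon L_{K(n)}S^0\longrightarrow L_{K(n)}L_{K(n+1)}S^0 . \]
The weak form predicts that $\eta$ has a retraction. The strong form predicts that the target is $L_{K(n)}(S^0\vee S^{-1})$. The groups $\mathcal F^s(E_*)$, for all $s$, form the $E_2$-term of a spectral sequence converging to $K_*(L_{K(n+1)}S^0)$ \cite{T4}.

For $n=1$ the strong form holds at odd primes \cite{SY,GHM}, while at $p=2$ only the weak form holds \cite{Be,BGH}. For general $n$ the following is known.
\begin{itemize}
\item Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou \cite{BMR} computed the cohomology with coefficients in the completion $\widehat L$, and proved the weak form when $p-1\nmid n$. Their Conjecture~1.1.1, the half sphere conjecture, implies the strong form for $p>n+1$.
\item OpenAI proved the strong form for $p>n+2$, as part of a result in all coheights \cite{O1}, and disproved the weak form for $n=p-1$, $p\ge5$ \cite{O2}. A failure of the predicted decomposition at $(p,n)=(3,2)$ is announced in the same series.
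\end{itemize}

We compute the cohomology of $L$ itself, with no condition on $p$ or $n$. It is larger than that of $\widehat L$ as soon as $n\ge2$. Let $N\colon S_{n+1}\to\Z_p^\times$ be the reduced norm, $G$ its kernel, and $G'$ the preimage of the torsion subgroup of $\Z_p^\times$.

\begin{theoremA}[Theorems \ref{thm:L} and \ref{thm:derived}]\label{A}
For every $p$ and $n\ge1$,
\[ H^*(G;L)=\Lambda(x_1,\dots,x_{n-1},y),\qquad |x_j|=1,\quad |y|=n+1. \]
For $p$ odd and $Z$ finite, $\Theta$ induces natural isomorphisms of $K_*(K)$-comodules
\[ \mathcal F^s(E^*(Z))\cong \mathcal A^s\otimes K^*(Z)\qquad(s\ge0), \]
where $\mathcal A^*=H^*(S_{n+1};L)$ has Poincar\'e series
\[ (1+t)\sum_{j\ge0,\ (p-1)\mid j}\left[\binom{n-1}{j}t^j+\binom{n-1}{j-1}t^{2n+1-j}\right]. \]
\end{theoremA}

Torii's theorem is the case $s=0$. For $H=G$, $G'$ or $S_{n+1}$ put $X_H=E_{n+1}^{h(H\rtimes\Gal)}$. Thus $X_{S_{n+1}}=L_{K(n+1)}S^0$, and $X_{G'}$ is the half sphere.

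\begin{theoremA}[Theorems \ref{thm:free}, \ref{thm:dim} and \ref{thm:strong}]\label{B}
Let $n\ge1$.
\begin{enumerate}
\item At every prime, $(E_n)^\vee_*(X_G)$ is a free $E_{n*}$-module of rank $2^n$.
\item For odd $p$,
\[ \dim_{K(n)_*}K(n)_*(L_{K(n+1)}S^0)=2\sum_{i\ge0}\binom{n}{i(p-1)} . \]
\item At every prime, $L_{K(n)}L_{K(n+1)}S^0\simeq L_{K(n)}(S^0\vee S^{-1})$ if and only if $p>n+1$. In that range $S^0\to X_{G'}$ is a $K(n)$-equivalence.
\end{enumerate}
\end{theoremA}

So the half sphere conjecture is true in its whole range, and the range cannot be enlarged. The strong form fails even at primes where the weak form holds. For example, the dimension is $8$ for $p=n=3$.

\begin{theoremA}[Theorems \ref{thm:nonsplit} and \ref{thm:two}]\label{C}
If $p$ is odd and $p-1$ divides $n$, then $\eta$ has no retraction. If $p=2$ and $n$ is odd, then $\eta$ has a retraction.
\end{theoremA}

Together with \cite[Corollary~B]{BMR}, this decides the weak form at all odd primes: it holds if and only if $p-1\nmid n$. Two questions at $p=2$ are not settled here, namely the weak form for even $n$ and the exact dimension of $K(n)_*(L_{K(n+1)}S^0)$.

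The one recent result on which Theorems \ref{A}--\ref{C} depend is the computation for $\widehat L$ in \cite{BMR}, stated as Theorem~\ref{thm:BMR}. Several ideas have predecessors. A torsor of lifts, a Cartier transfer and a fixed extension class are used in \cite{O1} to prove finiteness at large primes, and \cite{O3} proves finite generation of the homotopy groups of $L_{K(n)}S^0$ at all primes. We therefore claim no priority for the finiteness in Section~\ref{sec:fin}, although we prove it in full. Obstructing a retraction by comparing filtrations is the method of \cite{O2}. Obtaining a retraction by mapping to a perfect object is the method of \cite{BMR}.

The note is arranged as follows. In Section~\ref{sec:T} we describe the perfect closure of $L$ as a torsor under the Tate module of the Honda group. In Section~\ref{sec:fin} we prove a finiteness theorem, which allows us to pass from $\widehat L$ to the perfect closure. In Section~\ref{sec:der} we descend to $L$ and prove Theorem~\ref{A}. In Section~\ref{sec:top} we compute Morava $E$- and $K$-homology. In Section~\ref{sec:main} we prove the results on splitting.

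Throughout, $p$ is any prime unless we say otherwise, $n\ge1$ and $q=p^n$. The finite field $k$ contains $\F_{p^n}$ and $\F_{p^{n+1}}$, it is the residue field of both $E_n$ and $E_{n+1}$, and $\Gal=\Gal(k/\F_p)$. We write $\varphi$ for the $p$-th power map and $H_n$ for the Honda group of height $n$. Unadorned tensor products are over $k$.

\section{The Tate module of the Honda group}\label{sec:T}

\subsection{The field $L$}

Let $F_{n+1}$ be the formal group law of $E$ over $R=k[[u_n]]$, and $\GG$ its $p$-divisible group. The field $L$ is generated over $M_0=k((u_n))$ by the coefficients of an isomorphism $\Phi\colon F_{n+1}\to H_n$. It is a totally ramified Galois extension with group $S_n$. The action of $S_{n+1}$ extends to $L$, preserves $\Phi$ and commutes with $S_n$ \cite{Gr,T1}.

A \emph{level} is a field $M=L^U$ with $U$ open and normal in $S_n$. It is a local field with a continuous action of $S_{n+1}$. A subscript $\infty$ denotes perfect closure, and $\OO\supset\pp$ denote a valuation ring and its maximal ideal. The cochain complex $C^\bullet(H;L)$ is the union of the continuous cochain complexes $C^\bullet(H;M)$. Likewise $C^\bullet(H;L_\infty)$ is the union of the $C^\bullet(H;M^{1/q^r})$. Hence $H^*(H;L_\infty)$ is the colimit of $H^*(H;L)$ along $\varphi$. For $\widehat L$ we allow all continuous cochains.

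\begin{theorem}[{\cite[\S1.2 and Theorem~D]{BMR}}]\label{thm:BMR}
The field $\widehat L$ is perfect. The group $H^s(G;\widehat L)$ is one-dimensional over $k$ for $s=0$ and $s=n+1$, and is zero otherwise.
\end{theorem}

\begin{lemma}\label{lem:input}
We have $H^*(G;\widehat L)\cong H^*(G;L_\infty/\pp)$. For every level $M$ and every $t$, the classes killed by a power of $\varphi$ have finite index in $H^t(G;M/\OO)$.
\end{lemma}

\begin{proof}
The cochain groups of $\widehat L$ are complete and separable for the supremum norm, and the coboundaries have finite index among the cocycles. By the open mapping theorem for Polish groups, every sufficiently small cocycle is the coboundary of a $\pp$-valued cochain. If $z$ is a $\pp$-valued cocycle, then $\varphi^jz\to0$. Since $\varphi$ is bijective on $\pp$, we get $H^*(G;\pp_{\widehat L})=0$. The first claim follows, because $\widehat L/\pp=L_\infty/\pp$.

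Let $M'\supset M=L^U$ be another level, and take $a\in\OO_{M'_\infty}$ with nonzero trace to $M_\infty$. The valuation of $\mathrm{Tr}(a^{1/p^j})$ tends to $0$. So a $\pp$-valued cocycle of $\Gal(M'/M)$ is $\mathrm{Tr}(a^{1/p^j})$ times another $\pp$-valued cocycle for large $j$, and in positive degrees it is therefore a coboundary. Thus $\pp_{L_\infty}$ and $L_\infty$ are $U$-acyclic, and there is a spectral sequence
\[ H^i(U;H^j(G;L_\infty/\pp))\Longrightarrow H^{i+j}(G;M_\infty/\pp). \]
A compact $p$-adic Lie group has finite cohomology groups on finite modules \cite{Laz}. Hence $H^t(G;M_\infty/\OO)=\colim_\varphi H^t(G;M/\OO)$ is finite.
\end{proof}

\subsection{The torsor of splittings}

\begin{lemma}\label{lem:etale}
The \'etale quotient of $\GG_L$ is isomorphic to $\mathbf Q_p/\Z_p$. Each of $S_n$ and $S_{n+1}$ acts on it through the reduced norm or its inverse.
\end{lemma}

\begin{proof}
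We use Dieudonn\'e modules $\mathbb D$ over perfect rings \cite{Lau}. Since $\GG$ has dimension one, the Frobenius of $\det\mathbb D(\GG_{R_\infty})$ is $p$ times a unit. So this determinant corresponds to an \'etale $\Z_p$-local system. As $R_\infty$ is henselian, it is determined functorially by its closed fibre $\det\mathbb D(H_{n+1})$. The Frobenius of $\det\mathbb D(H_m)$ is $\pm p$ in a basis over $\F_p$, and the sign can be removed over $\F_{p^2}\subset k$. The group $S_m$ acts on this determinant through its reduced norm. The lemma now follows from $\det\mathbb D(\GG)=\det\mathbb D(H_n)\otimes\mathbb D(\GG^{\text{\'et}})$ over $L_\infty$.
\end{proof}

We obtain a $G$-equivariant extension $0\to H_n\to\GG_L\to\mathbf Q_p/\Z_p\to0$. Its splittings form a torsor under the affine group scheme $T=\varprojlim H_n[p^r]$. Put $T_r=p^rT$. Then $T/T_r=H_n[p^r]$, and $\OO(T/T_1)=k[\xi]/(\xi^q)$.

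\begin{lemma}\label{lem:torsor}
The torsor of splittings is $\operatorname{Spec}L_\infty$, and $(L_\infty)^{T_r}=L^{1/q^r}$.
\end{lemma}

\begin{proof}
Choose $\xi_1\ne0$ with $[p](\xi_1)=0$, and $\xi_j$ with $[p](\xi_j)=\xi_{j-1}$. The Weierstrass polynomials of $[p](X)/X^q$ and of $[p](X)-\xi_{j-1}$ are successively Eisenstein, of degrees $(p-1)q$ and $pq$. So $[M_0(\xi_r):M_0]=(p-1)p^{r-1}q^r$. This is the degree of the scheme of points of $\GG[p^r]_{M_0}$ that generate the \'etale quotient. That scheme is therefore reduced, and it remains so over the separable extension $L$. Its fibre over a generator is reduced and radicial of degree $q^r$. Since $[L:L^p]=p$, the fibre is $\operatorname{Spec}L^{1/q^r}$.
\end{proof}

Let $\rho\colon L_\infty\to L_\infty\otimes\OO(T)$ be the coaction. By Lemma~\ref{lem:etale},
\begin{equation}\label{eq:equiv}
\rho\, g=(g\otimes g_T^*)\,\rho,
\end{equation}
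where $g_T=N(g)^{\pm1}$ for $g\in S_{n+1}$ and $g_T=g^{\pm1}N(g)^{\pm1}$ for $g\in S_n$. The signs depend on conventions and will not matter. In particular $G$ commutes with $T$. For $g\in S_{n+1}$ let $\epsilon(g)\in\F_p^\times$ be the reduction of $g_T$.

\begin{lemma}\label{lem:theta}
There is a nonzero $\theta\in\Omega^1_L$ with $g\theta=\epsilon(g)\theta$ for all $g\in S_{n+1}$.
\end{lemma}

\begin{proof}
We have $\rho(L^{1/p})\subset L^{1/p}\otimes k[\xi^{q/p}]$, and the coefficient of $\xi^{q/p}$ is a derivation $\partial$ of $L^{1/p}$. If $a$ generates $L^{1/q}$ over $L$, then $\rho(a)-a$ generates the ideal $(\xi)$, so $\partial(a^{q/p})\ne0$. By \eqref{eq:equiv}, $g\partial g^{-1}=\epsilon(g)^{-1}\partial$. Transport $\partial$ to $L$ by $\varphi$, and take the dual basis of the line $\Omega_L^1$.
\end{proof}

\subsection{Cohomology of $T$}

\begin{lemma}\label{lem:HT}
We have $H^*(T;k)=\Lambda(x_1,\dots,x_{n-1})$, where $x_j$ is the class of the primitive element $\xi^{p^j}$, and $H^n(T;-)=0$. For $s>0$ the restriction $H^s(T_r;k)\to H^s(T_{r+1};k)$ is zero.
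\end{lemma}

\begin{proof}
For $n=1$ the group $T$ is of multiplicative type, and there is nothing to prove. For $n\ge2$ the dual of $\OO(T)$ is the coordinate ring of the dual formal group of $H_n$. This is a power series ring in $n-1$ variables, and the representations of $T$ are its discrete modules. So $H^n(T;-)=0$, and $H^*(T;k)$ is exterior on the $(n-1)$-dimensional space of primitives. The nonlinear terms of $H_n(X,Y)$ have degree at least $q$, so $\xi^{p^j}$ is primitive for $j\ge1$. These elements vanish on $T_1$, and $(T_r,T_{r+1})\cong(T,T_1)$.
\end{proof}

\begin{lemma}\label{lem:LH}
Let $V$ be a bounded below complex of representations of $T$ such that $H^*(T;V)\to H^*(V)$ is onto. Then $H^*(T;V)\cong H^*(T;k)\otimes H^*(V)$ as $H^*(T;k)$-modules.
\end{lemma}

\begin{proof}
Lifts of a basis of $H^*(V)$ define an isomorphism from a sum of shifts of $k$ to $V$ in the derived category.
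\end{proof}

The complex $Y=C^\bullet(G;L_\infty)$ is a differential graded algebra in representations of $T$. Its terms $L_\infty\otimes_LC^s(G;L)$ are $T_r$-acyclic by faithfully flat descent, so $H^*(T_r;Y)=H^*(G;L^{1/q^r})$. The unit of $Y$ gives a ring homomorphism $H^*(T;k)\to H^*(G;L)$. We denote the image of $x_j$ again by $x_j$, and put $e=x_1\cdots x_{n-1}$, so that $e=1$ if $n=1$.

\begin{lemma}\label{lem:kappa}
There is an additive $G$-equivariant map $\kappa\colon L\to L$ with $\kappa(a^qb)=a\kappa(b)$ and $\kappa_*(e)=e$.
\end{lemma}

\begin{proof}
Choose a nonzero $T$-invariant functional $\int\colon\OO(T/T_1)\to k$. It induces an $L$-linear $G$-map $\int\colon L^{1/q}=(L_\infty\otimes\OO(T/T_1))^T\to L$. The effect of this map on cohomology is
\[ H^*(T_1;Y)=H^*(T;Y\otimes\OO(T/T_1))\longrightarrow H^*(T;Y). \]
With $k$ in place of $Y$, this homomorphism is onto in degree $n-1$, because $H^n(T;-)=0$. The $q$-th power map identifies the $T_1$-torsor $L_\infty/L^{1/q}$ with the $T$-torsor $L_\infty/L$. Hence $e^{1/q}\in H^{n-1}(G;L^{1/q})$ is the image of a generator of $H^{n-1}(T_1;k)$. After rescaling $\int$, we may take $\kappa(a)=\int a^{1/q}$.
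\end{proof}

\section{Finiteness}\label{sec:fin}

\subsection{Duality}

Let $H$ be $G$ or $G'$. It has dimension $d=n^2+2n$, and its adjoint representation has trivial determinant. By Lazard \cite{Laz}, the trivial module $\F_p$ has a resolution $P$ by finitely generated free $\F_p[[H]]$-modules, and the only cohomology of the dual complex $P^*$ is the trivial module $\F_p$ in degree $d$. For any $\F_p[[H]]$-module $V$ we define $H^*(H;V)$ by $P^*\otimes_HV$ and $H_*(H;V)$ by $P\otimes_HV$. For compact modules and their unions this is continuous cohomology. The following lemma allows $H$ to have $p$-torsion.

\begin{lemma}\label{lem:dual}
If $H^s(H;V)=0$ for all large $s$, then $H^s(H;V)\cong H_{d-s}(H;V)$ for all $s\in\Z$.
\end{lemma}

\begin{proof}
Let $\widehat P$ be the cone of a quasi-isomorphism $P[-d]\to P^*$. We must show that $\widehat P\otimes_HV$ is acyclic, and we know this in large degrees. Let $H_0\subset H$ be an open normal uniform subgroup. Since $\F_p[[H_0]]$ has finite global dimension, $\widehat P$ is contractible over it. So $\widehat P\otimes_{H_0}V$ is an acyclic complex of free $\F_p[H/H_0]$-modules, with coinvariants $\widehat P\otimes_HV$. The cohomology of the coinvariants is thus, up to a shift, the Tate cohomology of $H/H_0$ with coefficients in a module of cycles. By \cite[Theorem~1.1]{BCR}, the Tate cohomology of a finite group with coefficients in any module vanishes in all degrees if it vanishes in sufficiently many consecutive degrees.
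\end{proof}

\subsection{Cochains modulo bounded cochains}

For a vector space $Q$ over a finite field, let $Q^\sharp$ be the space of all sequences in $Q$ modulo those that take finitely many values. The functor $Q\mapsto Q^\sharp$ is exact, and $Q^\sharp=0$ if and only if $Q$ is finite.

Let $M$ be a level, or a finite purely inseparable extension of one. Let $D(M)$ be the complex of all sequences in $C^\bullet(G;M)$ modulo the uniformly bounded ones.

\begin{lemma}\label{lem:sharp}
$H^*(D(M))=H^*(G;M/\OO)^\sharp$.
\end{lemma}

\begin{proof}
The complex $D(M)$ is the quotient of $C^\bullet(G;M/\OO)^{\mathbf N}$ by $\colim_cC^\bullet(G;\pp^{-c}/\OO)^{\mathbf N}$. Each $H^t(G;\pp^{-c}/\OO)$ is finite. So the cohomology of the subcomplex is the space of finitely valued sequences in $H^*(G;M/\OO)$, which injects into $H^*(G;M/\OO)^{\mathbf N}$.
\end{proof}

Put $D=\colim_{M,r}D(M^{1/q^r})$. This is a differential graded $Y$-module. For a level $M=L^U$ its terms are $L_\infty\otimes_MD^s(M)$, and the group scheme $U\ltimes T$ acts on it through $L_\infty$. By faithfully flat descent,
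\begin{equation}\label{eq:D}
H^*(U\ltimes T_r;D)=H^*(D(M^{1/q^r})),\qquad H^*(T;D)=\colim_MH^*(D(M)).
\end{equation}
The action of $H^*(T;k)$ on the second group is the cup product with its image in $H^*(G;L)$.

\begin{lemma}\label{lem:ezero}
The class $e$ acts as zero on $H^*(T;D)$.
\end{lemma}

\begin{proof}
The map $\kappa$ is determined by the finitely many values $\kappa(u_n^i)$ with $0\le i<q$. So it preserves every large level $M$. On $M$ it satisfies $v(\kappa a)\ge v(a)/q-c_0$ for some constant $c_0$, so it preserves $\pp^{-c}$ for large $c$. For large $M$ and $c$ we may regard $e$ as a class in $H^{n-1}(G;\pp^{-c})$ with $\kappa e=e$. For $z\in H^t(G;M/\OO)$ and every $j$ we then have
\[ e\cdot z=\kappa^j(e)\cdot z=\kappa^j(e\cdot\varphi^{nj}z)\quad\text{in }H^{t+n-1}(G;M/\pp^{-c}). \]
By Lemma~\ref{lem:input}, the map $z\mapsto e\cdot z$ has finite image. Hence it induces zero on $H^t(D(M))$.
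\end{proof}

\begin{lemma}\label{lem:onto}
The map $H^t(T;D)\to H^t(D)$ is onto for all $t$.
\end{lemma}

\begin{proof}
We use induction on $t$, so we may assume that $T$ acts trivially on $H^j(D)$ for $j<t$. Fix a level $M=L^U$, and put $\Pi_r=U\ltimes T_r$ and $Q=H^t(G;M/\OO)$. By \eqref{eq:D} and Lemma~\ref{lem:sharp}, the direct system $\{H^t(\Pi_r;D)\}_r$ is
\[ Q^\sharp\xrightarrow{\varphi^n}Q^\sharp\xrightarrow{\varphi^n}\cdots . \]

Call a direct system of vector spaces essentially constant if it is isomorphic to a constant one as an ind-object. Such systems are closed under kernels, cokernels and extensions. Let $V$ be a representation of $\Pi_0$ on which $T$ acts trivially. In the spectral sequence
\[ H^i(U;H^j(T_r;k)\otimes V)\Longrightarrow H^{i+j}(\Pi_r;V), \]
the rows $j>0$ have zero transition maps by Lemma~\ref{lem:HT}. So $\{H^s(\Pi_r;V)\}_r$ is essentially constant. It follows that $\{H^t(\Pi_r;\tau_{<t}D)\}_r$ is essentially constant too. There are compatible exact sequences
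\[ 0\to H^t(\Pi_r;\tau_{<t}D)\longrightarrow H^t(\Pi_r;D)\longrightarrow H^t(D). \]
Hence the kernel of $H^t(\Pi_0;D)\to\colim_rH^t(\Pi_r;D)$ dies at a single finite stage. This means that for some $a$, the map $\varphi$ is injective on $\varphi^aQ^\sharp=(\varphi^aQ)^\sharp$.

So $\varphi$ has finite kernel on $\varphi^aQ$. By Lemma~\ref{lem:input}, it is locally nilpotent on a submodule of finite index. That submodule is an Artinian $\F_p[[\varphi]]$-module, and hence $\varphi$ has finite cokernel on $\varphi^aQ$. Therefore $\varphi$ is bijective on $\varphi^aQ^\sharp$, and $Q^\sharp\to\colim_\varphi Q^\sharp$ is onto. Taking the colimit over $M$ completes the induction.
\end{proof}

\begin{theorem}\label{thm:finite}
For every sufficiently large level $M$ and every $t$, the group $H^t(G;M)$ is finite. Moreover $H^*(G;L_\infty)\cong H^*(G;\widehat L)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:LH} and \ref{lem:onto}, $H^*(T;D)\cong H^*(T;k)\otimes H^*(D)$. The top class of $H^*(T;k)$ acts as zero by Lemma~\ref{lem:ezero}, so $H^*(D)=0$. By \eqref{eq:D}, each $H^t(G;M/\OO)$ is finite.

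Lemma~\ref{lem:dual}, applied to $V=(M/\OO)^\sharp$, shows that each $H_t(G;M/\OO)$ is finite as well. The residue pairing identifies the Pontryagin dual of $M/\OO$ with the lattice of regular forms in $\Omega^1_M$. So this lattice has finite cohomology groups. For large $M$ we have $\Omega^1_M=M\theta$ with $\theta$ fixed by $G$. Hence $H^t(G;\pp_M)$ and $H^t(G;M)$ are finite.

The finite group $H^t(G;\pp_M)=\varprojlim_jH^t(G;\pp_M/\pp_M^j)$ embeds in one term of the limit, so $\varphi$ is nilpotent on it. Therefore $H^*(G;L_\infty)\cong H^*(G;L_\infty/\pp)$, and Lemma~\ref{lem:input} gives the last claim.
\end{proof}

\section{The higher derived functors}\label{sec:der}

\subsection{Cohomology of $L$}

\begin{theorem}\label{thm:L}
We have $H^*(G;L)=\Lambda(x_1,\dots,x_{n-1},y)$ with $|y|=n+1$. The classes $1$ and $y$ map to a basis of $H^*(G;L_\infty)$.
\end{theorem}

\begin{proof}
Since $H^t(G;M)$ is finite for large $M$, it maps onto its colimit along $\varphi$. So $H^*(T;Y)\to H^*(Y)$ is onto. Apply Lemma~\ref{lem:LH} together with Theorems \ref{thm:BMR} and \ref{thm:finite}. The relation $y^2=0$ holds because the top degree is $2n$.
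\end{proof}

\begin{lemma}\label{lem:weight}
Let $p$ be odd. Then $S_{n+1}/G$ acts on each $x_j$ by $\epsilon$, and on $y$ by $\epsilon^{-n}$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:equiv}. For the second it suffices to show that the action on the line $H^{2n}(G;L)$ is by $\epsilon^{-1}$. A pro-$p$ group acts trivially on this line, so we need only consider $G'/G$.

Choose a level $M=L^U$ with $U$ uniform and $\theta\in\Omega^1_M$. The group $U$ is a pro-$p$ Poincar\'e group of dimension $n^2$. The spectral sequence $H^i(U;H^j(G;L))\Rightarrow H^{i+j}(G;M)$ shows that $H^s(G;M)=0$ for $s>d$, and that $H^d(G;M)\cong H^{2n}(G;L)$ as representations of $G'/G$. By Lemmas \ref{lem:theta} and \ref{lem:dual},
\[ (H^{2n}(G;L)\otimes\epsilon)^{G'/G}\cong H^d(G';\Omega^1_M)\cong H_0(G';\Omega^1_M). \]
The right side is nonzero, because the residue $\Omega^1_M\to k$ is invariant.
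\end{proof}

For $I\subset\{1,\dots,n-1\}$ put $x_I=\prod_{j\in I}x_j$. For odd $p$ it follows that $H^*(G';L)$ has the basis
\begin{equation}\label{eq:basis}
x_I\quad(|I|\equiv0\bmod p-1),\qquad x_Iy\quad(|I|\equiv n\bmod p-1),
\end{equation}
and that $S_{n+1}/G'\cong\Z_p$ acts trivially on it. Put $j=|I|$ in the first family and $j=n-|I|$ in the second. For each multiple $j$ of $p-1$ we find $\binom{n-1}{j}$ classes of degree $j$ and $\binom{n-1}{j-1}$ classes of degree $2n+1-j$. The total number is $\sum_i\binom{n}{i(p-1)}$.

\subsection{Milnor operations}

In this subsection $p$ is odd and $Z$ is finite. We recall two results of Torii \cite[\S\S4.4, 5.2, 6.2]{T2}. First, $\Theta$ induces an isomorphism
\begin{equation}\label{eq:Theta}
L_*\otimes_{E_*}E^*(Z)\cong L\otimes K^*(Z),
\end{equation}
equivariant for $\Gal\ltimes(S_n\times S_{n+1})$, where $S_{n+1}$ acts trivially on $K^*(Z)$. Second, certain $L_*$-linear combinations $\widehat Q_i$ of the Milnor operations of $E$ commute with $S_{n+1}$, and on the invariants they equal the Milnor operations $Q_i$ of $K$. The $\widehat Q_i$ and the group $\Gal\ltimes S_n$ therefore act on every $\mathcal F^s(E^*(Z))$.

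\begin{theorem}\label{thm:derived}
The algebra $\mathcal A^*=H^*(S_{n+1};L)$ is free over $\Lambda(\zeta)$, with $|\zeta|=1$, on lifts of the classes \eqref{eq:basis}. There are natural isomorphisms of $K_*(K)$-comodules
\[ \mathcal F^s(E^*(Z))\cong\mathcal A^s\otimes K^*(Z), \]
where $\Gal\ltimes S_n$ acts diagonally and the Milnor operations act on the second factor.
\end{theorem}

\begin{proof}
The first claim follows from the Hochschild--Serre spectral sequence for $S_{n+1}/G'\cong\Z_p$. The isomorphism \eqref{eq:Theta} is defined over a level, where it is linear and hence continuous. By $L$-linearity it carries $\widehat Q_i$ to $1\otimes Q_i$. Now take cohomology. The group action and the Milnor operations determine the comodule structure by \cite[\S5.4]{T2}.
\end{proof}

By naturality, the theorem also applies to the cofiltered systems indexed by the finite spectra over an arbitrary spectrum. This completes the proof of Theorem~\ref{A}.

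\section{Morava homology of the $K(n+1)$-local sphere}\label{sec:top}

\subsection{The descent spectral sequence}

Let $H$ be $G$, $G'$ or $S_{n+1}$, and let $A_H^\bullet$ be the $K(n+1)$-local $E_{n+1}$-Adams resolution of $X_H$. It is a cosimplicial $E_\infty$-ring. By \cite{DH}, $\pi_*A_H^s$ is the ring of continuous functions from the profinite set $(S_{n+1}\rtimes\Gal)^s\times S_{n+1}/H$ to $E_{n+1,*}$. By the Hopkins--Ravenel theorem the Tot tower is pro-constant with value $X_H$; see \cite[Appendix~A]{DH} and \cite{Ma}. So its totalization commutes with every exact functor, and the resulting spectral sequences have a horizontal vanishing line at a finite page.

Each $A_H^s$ is Landweber exact, so $\pi_0(E_n\wedge A^s_H)$ is flat over $E_{n,0}$. Let $\mm$ be the maximal ideal of $E_{n,0}$. For an $E_{n,0}$-module $V$ of finite length put
\[ \CC_H(V)=V\otimes_{E_{n,0}}\pi_0(E_n\wedge A_H^\bullet). \]
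This is an exact functor of $V$. The ring $\pi_0(E_n\wedge E_{n+1})/\mm$ classifies isomorphisms $F_{n+1}\to H_n$, so it is $k\otimes_{\F_p}L$, which is coinduced from the $S_{n+1}$-module $L$. Shapiro's lemma gives a multiplicative $S_n$-equivariant quasi-isomorphism
\[ \CC_H(k)\longrightarrow C^\bullet(H;L) \]
(cf.\ \cite{T4}). In particular we have a spectral sequence
\begin{equation}\label{eq:SS}
H^*(H;L)\otimes K_*\Longrightarrow K_*(X_H).
\end{equation}

\subsection{Morava $E$-homology}

\begin{lemma}\label{lem:lift}
For every $r$, the map $H^*\CC_G(E_{n,0}/\mm^r)\to H^*\CC_G(k)$ is onto.
\end{lemma}

\begin{proof}
Write $\CC_r=\CC_G(E_{n,0}/\mm^r)$. The map is a homomorphism of $E_{n,0}$-algebras, so it suffices to lift the $x_j$ and $y$.

The simplicial scheme $\operatorname{Spec}\CC_r$ carries a cartesian $p$-divisible group of height $n+1$, coming from $A_G^\bullet$. Its connected part is the pullback of the universal deformation $\GG_n$ of $H_n$. Its \'etale quotient has a cartesian trivialization modulo $\mm$ by Lemma~\ref{lem:etale}, and this lifts uniquely through the nilpotent ideal $\mm$. The splittings of the $p^r$-torsion thus form a cartesian $\GG_n[p^r]$-torsor. Pushing it out along homomorphisms to $\mathbf G_a$ gives a map
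\[ \Hom(\GG_n[p^r],\mathbf G_a)\longrightarrow H^1(\CC_r). \]
Over $E_{n,0}/\mm^r$ the source is the Lie algebra of the dual of $\GG_n$. This is free of rank $n-1$, and its formation commutes with base change. Hence the $x_j$ lift.

For $y$ we use Witt vectors. The cohomology groups of $W_r(\CC_1)$ are finite, and taking the summand on which $\varphi$ is bijective is an exact functor. For $H^{n+2}(\CC_1)$ this summand is zero by Theorem~\ref{thm:L}, while for $H^{n+1}(\CC_1)$ it is $ky$. By induction on $r$, the class $y$ lifts to $H^{n+1}(W_r(\CC_1))$. The last ghost component $W_r(\CC_r)\to\CC_r$ factors through $W_r(\CC_1)$, and it reduces to $\varphi^{r-1}$ modulo $\mm$. So the generator $\varphi^{r-1}y$ of $ky$ lifts to $H^{n+1}(\CC_r)$.
\end{proof}

\begin{theorem}\label{thm:free}
The module $(E_n)^\vee_*(X_G)=\pi_*L_{K(n)}(E_n\wedge X_G)$ is free of rank $2^n$ over $E_{n*}$. The spectral sequence \eqref{eq:SS} collapses for $H=G$.
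\end{theorem}

\begin{proof}
Lifts of a basis of $H^*(\CC_1)$ give a map from a sum of shifts of $E_{n,0}/\mm^r$ to $\CC_r$. It is a map of complexes of flat modules and a quasi-isomorphism modulo $\mm$, so it is a quasi-isomorphism. Passing to the limit over $r$, we see that the spectral sequence of $L_{K(n)}(E_n\wedge A_G^\bullet)$ has a free $E_2$-term of rank $2^n$. Its reduction modulo $\mm$ is the $E_2$-term of \eqref{eq:SS}.

Let the central element $a=1+p$ act simultaneously on $E_n$, on every copy of $E_{n+1}$, and on $X_G$. This is a cosimplicial automorphism. Since $[a]$ commutes with all isomorphisms of formal groups, it acts trivially on $\pi_0$ and by $a^m$ on $\pi_{2m}$. Differentials commute with this action and change $m$. As the $E_2$-term is torsion free, they all vanish.
\end{proof}

\subsection{Morava $K$-homology}

\begin{theorem}\label{thm:dim}
Let $p$ be odd. Then $K_*(X_{G'})$ has dimension $\sum_i\binom{n}{i(p-1)}$ over $K_*$, and $K_*(L_{K(n+1)}S^0)$ has twice this dimension.
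\end{theorem}

\begin{proof}
The spectrum $X_{G'}$ is the $G'/G$-invariant summand of $X_G$. So $K_*(X_{G'})=(E_n)^\vee_*(X_{G'})/\mm$ has a filtration whose associated graded module has the basis \eqref{eq:basis}. By \cite[Proposition~8.1]{DH} there is a fibre sequence
\begin{equation}\label{eq:fib}
L_{K(n+1)}S^0\longrightarrow X_{G'}\xrightarrow{\psi-1}X_{G'},
\end{equation}
where $\psi$ is a topological generator of $S_{n+1}/G'$. We have to show that $\psi$ acts trivially on $K_*(X_{G'})$. It acts trivially on the associated graded module, and it commutes with $\F_q^\times\subset S_n$. So it suffices to show that in each degree the basis elements have distinct characters under $\F_q^\times$.

The first family in \eqref{eq:basis} lies in even degrees and the second in odd degrees. By \eqref{eq:equiv}, an element $\delta\in\F_q^\times$ acts on $x_j$ by $\delta^{\pm p^j}$ times an element of $\F_p^\times$ that is independent of $j$. It acts on $w$ by $\delta^{\pm1}$. Take two basis elements of the same family, indexed by $I\ne I'$, and move them to the same degree by a power of $w$. Since $|I|\equiv|I'|\bmod p-1$, the ratio of their characters is $\delta^{\pm b\pm m}$, where
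\[ b=\Bigl|\sum_{j\in I}p^j-\sum_{j\in I'}p^j\Bigr|,\qquad m=\tfrac12\bigl||I|-|I'|\bigr|. \]
Let $l$ be the largest element of the symmetric difference of $I$ and $I'$. Then $p^l/2<b<q/2$ and $m\le l/2$. Hence $0<b\pm m<q-1$, and the ratio is nontrivial.
\end{proof}

\section{Main theorems}\label{sec:main}

\subsection{The strong form}

\begin{theorem}\label{thm:strong}
If $p>n+1$, then $S^0\to X_{G'}$ and $S^0\vee S^{-1}\to L_{K(n+1)}S^0$ are $K(n)$-equivalences. If $p\le n+1$, then $K_*(L_{K(n+1)}S^0)$ is not isomorphic to $K_*(S^0\vee S^{-1})$.
\end{theorem}

\begin{proof}
If $p>n+1$, the basis \eqref{eq:basis} consists of $1$ alone, so the unit of $X_{G'}$ is a $K(n)$-equivalence. The unit is fixed by $\psi$, and \eqref{eq:fib} gives the second equivalence. If $3\le p\le n+1$, the dimension in Theorem~\ref{thm:dim} is greater than $2$.

Let $p=2$, and let $\chi\colon S_{n+1}\to\Z_2^\times\to C_2$ be the sign of the reduced norm. By Theorem~\ref{thm:L} and the Hochschild--Serre spectral sequence, $H^s(\Z_2^\times;k)\to H^s(S_{n+1};L_\infty)$ is injective for $s\le n+1$. Hence $\chi^2\ne0$ in $H^2(S_{n+1};L)$. The character $\chi$ defines a $C_2$-Galois extension $X''$ of $L_{K(n+1)}S^0$ mapping to $E_{n+1}$. This gives cosimplicial maps
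\[ C^\bullet(C_2;S^0)\longrightarrow C^\bullet(C_2;X'')\longrightarrow A^\bullet_{S_{n+1}}, \]
and so a map from the Atiyah--Hirzebruch spectral sequence of $K^*(BC_2)$ to \eqref{eq:SS}. There $\chi^2$ detects the Euler class of a complex line bundle, so it is a permanent cycle. It is not a boundary in \eqref{eq:SS}, since $d_2=0$ by parity. Together with the unit it shows that $\dim_kK_0(L_{K(n+1)}S^0)\ge2$.
\end{proof}

\subsection{The weak form at odd primes}

In this subsection $p$ is odd and $n=f(p-1)$. The field $\mathbf Q_{p^f}(\zeta_p)$ has degree $n$, so its ring of integers $\mathfrak o$ embeds in $\mathrm{End}(H_n)$. We obtain a subgroup $C_p\times\nu$ of $S_n$, where $C_p=\langle\gamma\rangle$ and $\nu=\F_{p^f}^\times$. Filtrations refer to the homotopy fixed point spectral sequence of $C_p$.

\begin{lemma}\label{lem:upper}
Suppose that $\eta$ has a retraction. Let $V$ be a finite $E_n$-module with a compatible action of $C_p$. Then no element of $\pi_*V^{hC_p}$ is detected in a filtration $s\ge2n+2$.
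\end{lemma}

\begin{proof}
Suppose that $z$ is such an element. The module $V$ is the homotopy limit of its smash products with generalized Moore spectra of type $n$ \cite{HS}, and these have finite homotopy groups. Since $z$ is nonzero on a finite skeleton of $EC_p$, it has a nonzero image $z'\in\pi_*W^{hC_p}$ for one such smash product $W$. The functor $W\wedge-$ inverts $K(n)$-equivalences. So $W$ is an equivariant retract of $W\wedge L_{K(n+1)}S^0$, and it suffices to show that $z'$ vanishes there.

The spectrum $(W\wedge L_{K(n+1)}S^0)^{hC_p}$ is the totalization of the diagonal of $C^\bullet(C_p;W\wedge A^\bullet_{S_{n+1}})$. The $E_2$-term of its spectral sequence is the hypercohomology $H^s(C_p;\CC_{S_{n+1}}(\pi_tW))$, and the image of $z'$ has filtration at least $2n+2$. We show that this $E_2$-term vanishes for $s>2n+1$.

Filtering $\pi_tW$, we may replace it by $k$. The hypercohomology is then $H^s(S_{n+1};L^{C_p})$. This is zero for large $s$, because $p-1\nmid n+1$ and so $S_{n+1}$ has no $p$-torsion. On the other hand, $H^*(S_{n+1};L)$ vanishes above degree $2n+1$ by Theorem~\ref{thm:derived}. So for $s>2n+1$ the hypercohomology equals Tate hypercohomology, which is periodic. Hence it vanishes for all $s>2n+1$.
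\end{proof}

The next construction follows the method of quotients by norms of Hill, Hopkins and Ravenel \cite{HHR}.

\begin{lemma}\label{lem:lower}
If $f\ge2$, there is a finite $E_n$-module $V$ with a compatible action of $C_p$ and an element of $\pi_0V^{hC_p}$ detected in filtration $2n+2$.
\end{lemma}

\begin{proof}
Let $\omega$ be the faithful character by which $\nu$ acts on the line $\ell=\pi_2E_n/\mm$. The contravariant Dieudonn\'e module of $H_n$ is free of rank one over $W(k)\otimes_{\Z_p}\mathfrak o$. So its reduction $\overline{\mathbb D}$ is the sum of the eigenspaces for $\omega^{p^i}$, $0\le i<f$, each isomorphic to $k[\gamma]/(\gamma-1)^{p-1}$. By deformation theory,
\[ \mm/(p,\mm^2)\cong\ell\otimes(\overline{\mathbb D}/\ell)^*. \]
The nontrivial eigenspaces of this space thus have the characters $\omega^{1-p^i}$, $0<i<f$, and they are cyclic $k[\gamma]$-modules of dimension $p-1$. Lift a generator of each to an eigenvector in $\mm$. Multiply it by the $(p^i-1)$-st power of a unit in $\pi_2E_n$ with character $\omega$. We obtain elements $t_i\in\pi_{2(p^i-1)}E'$, where $E'=E_n^{h\nu}$.

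Up to units, the $\gamma^jt_i$ with $0\le j\le p-2$ are the coordinates with nontrivial character in a system of $\nu$-eigencoordinates on $E_{n,0}$. They therefore form a regular sequence in $\pi_*E'$. The quotient by the ideal $J$ that they generate is concentrated in degrees divisible by $2(p^f-1)$.

Let $P$ be the tensor product over $E'$ of the cofibres $E'/t_i$, and put $V'=E'\otimes_{(E')^{\wedge p}}P^{\wedge p}$. Here $C_p$ permutes the factors, and $(E')^{\wedge p}\to E'$ is the equivariant $E_\infty$-map that extends the identity. There is an equivariant map $E'\to V'$. The underlying module of $V'$ is the tensor product of all the $E'/\gamma^jt_i$ with $0\le j\le p-1$. Hence $V'$ is built from copies of a module with homotopy $\pi_*E'/J$, suspended by $\sum_{i\in I}(2p^i-1)$ for the subsets $I\subset\{1,\dots,f-1\}$. Since $p\ge3$ and $f\ge2$,
\[ 2(p^f-1)-\sum_{i=1}^{f-1}(2p^i-1)\ \ge\ p^f+p+f-3\ >\ 2n+1. \]
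It follows that $\pi_tV'=0$ for $-(2n+1)\le t<0$, and that $\pi_0V'=\pi_0E'/J$.

Let $\lambda$ be a faithful complex character of $C_p$. The map $S^0\to S^{(n+1)\lambda}$ defines an element of $\pi_0(V'\wedge S^{(n+1)\lambda})^{hC_p}$. On the $E_2$-page it is represented by the Euler class in $H^{2n+2}(C_p;\pi_0V')$. This class is nonzero, because its image in $H^{2n+2}(C_p;k)$ is nonzero. A differential that hits it would start in $H^{2n+2-r}(C_p;\pi_{1-r}V')$ with $2\le r\le2n+2$, and these groups vanish. Finally put $V=E_n\otimes_{E'}V'\wedge S^{(n+1)\lambda}$. It has $V'\wedge S^{(n+1)\lambda}$ as an equivariant retract, since $|\nu|$ is prime to $p$.
\end{proof}

\begin{theorem}\label{thm:nonsplit}
If $p$ is odd and $p-1$ divides $n$, then $\eta$ has no retraction.
\end{theorem}

\begin{proof}
For $f\ge2$, combine Lemmas \ref{lem:upper} and \ref{lem:lower}. For $f=1$ take $V=E_n$. By the calculation of Hopkins and Miller (see \cite[\S2]{Na}), the image of $\beta_1^{(p-1)^2}$ in $\pi_*E_{p-1}^{hC_p}$ is nonzero and is detected in filtration $2(p-1)^2$. Since $2(p-1)^2\ge2p=2n+2$, Lemma~\ref{lem:upper} applies.
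\end{proof}

\subsection{The weak form at the prime $2$}

In this subsection $p=2$ and $n$ is odd. We map $X_{G'}$ to a ring with odd Euler characteristic, and then use the transfer, as Becker and Gottlieb do for fibre bundles.

\begin{lemma}\label{lem:RP}
The total dimension of $H^*(G';L_\infty)$ is $n+2$.
\end{lemma}

\begin{proof}
The Hochschild--Serre spectral sequence for $G\subset G'$ has $E_2=k[\chi]\otimes\Lambda(y)$. Its only possible differential is given by $d_{n+2}(y)=c\chi^{n+2}$. It suffices to show that $c\ne0$, which holds if $\chi$ is nilpotent in $H^*(G';\F_2)$. The only involution in $G'$ is $-1$, and $N(-1)=(-1)^{n+1}=1$. By compactness, $\chi$ factors through a finite quotient of $G'$ on all of whose involutions it is trivial. A cohomology class of a finite group that vanishes on all elementary abelian $2$-subgroups is nilpotent \cite{Qu}.
\end{proof}

\begin{lemma}\label{lem:perf}
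There is a map of $E_\infty$-rings $X_{G'}\to B$ such that $B$ is $K(n)$-local and $K_*(B)$ has finite odd dimension.
\end{lemma}

\begin{proof}
For an $E_\infty$-ring $A$ there are two natural $E_\infty$-maps $\mathrm{can},\Fr\colon A\to A^{tC_2}$, the second being the Tate-valued Frobenius \cite[\S IV.1]{NS}. Take $A=A^s_{G'}$, so that $\pi_0A=C(\Sigma,E_{n+1,0})$ for a profinite set $\Sigma$. Then $\pi_0A^{tC_2}=(\pi_0A)((\xi_1))/[2](\xi_1)$ is flat over $\pi_0A$ via $\mathrm{can}$. Modulo $I_n$ it is $C(\Sigma,k((\xi_1)))$, and $k((\xi_1))=M_0^{1/q}$ as in Lemma~\ref{lem:torsor}. So on $K_0$ the map $\mathrm{can}$ is the inclusion of $K_0(A)$ into its ring of $q$-th roots.

Evaluation at a point of $\Sigma$ is an $E_\infty$-map to $E_{n+1}$, so $\Fr$ is computed pointwise. On $\pi_0E_{n+1}$ it is the total power operation, which classifies the quotient of the formal group by the subgroup generated by $\xi_1$ \cite{AHS}. Over $k[[\xi_1]]$ the $q$-th Frobenius twist of $\GG/\langle\xi_1\rangle$ is $\GG/\GG[2]\cong\GG$. So $\Fr(u_n)^q$ has the same valuation as $u_n$. Thus $\Fr(u_n)$ is a uniformizer, and $\Fr\colon M_0\to k((\xi_1))$ is a topological isomorphism. As $A$ and $A^{tC_2}$ are Landweber exact, $\Fr$ is a $K(n)$-equivalence.

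We obtain an endomorphism $\phi=\Fr^{-1}\circ\mathrm{can}$ of the cosimplicial $E_\infty$-ring $L_{K(n)}A^\bullet_{G'}$, and hence of its totalization $L_{K(n)}X_{G'}$. Let $B$ be the $K(n)$-local colimit along $\phi$. On $\CC_{G'}(k)$ the map $\phi$ is injective, and its image is the subring of $q$-th powers. So the colimit of $\CC_{G'}(k)$ along $\phi$ is its perfection. Because of the vanishing line, the colimit of \eqref{eq:SS} is a convergent spectral sequence
\[ H^*(G';L_\infty)\otimes K_*\Longrightarrow K_*(B). \]
Its $E_2$-term has odd dimension by Lemma~\ref{lem:RP}, and differentials preserve the parity of the dimension.
\end{proof}

\begin{theorem}\label{thm:two}
If $p=2$ and $n$ is odd, then $\eta$ has a retraction.
\end{theorem}

\begin{proof}
Since $K_*(B)$ is finite-dimensional, $B$ is dualizable in the $K(n)$-local category \cite[Theorem~8.6]{HS}. The trace of multiplication is a map $B\to L_{K(n)}S^0$, and its composite with the unit is the categorical dimension $\dim B\in\pi_0L_{K(n)}S^0$. The image of $\dim B$ in $\pi_0E_n$ is the Euler characteristic of the finite $E_n$-module $L_{K(n)}(E_n\wedge B)$. This integer is congruent to $\dim K_*(B)$ modulo $2$. So it is a unit, and $\dim B$ is a self-equivalence of $L_{K(n)}S^0$. The unit of $B$ factors through $\eta$, and the theorem follows.
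\end{proof}

\end{document}
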